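\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\def\bx{{\bf x}}
\def\by{{\bf y}}
\def\bz{{\bf z}}
\def\bxs{{\bf x}_\star}
\def\b{\beta}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\SN{\mathbb{S}_N}
\def\eps{\varepsilon}
\def\KL{{\rm KL}}
\def\Var{{\rm Var}}
\def\Ent{{\rm Ent}}
\def\Ea{\mathcal{E}}
\def\Ga{\mathcal{G}}
\def\Ba{\mathcal{B}}
\def\bR{\overline{R}}
\def\bZ{\overline{Z}}
\def\indic{\mathbb{I}}

\begin{document}

\title[Activated spin glass dynamics]{Activated dynamics for spherical spin glasses on a lattice:\\ mosaic length and barrier exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}
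\thanks{{\bf AMS (2020) Subject Classification:} Primary: 82C44. Secondary: 82D30, 60K35, 60J60.}

\begin{abstract}
We place a spherical mixed $p$-spin system of $N$ spins at each site of a $d$-dimensional torus of side $L$, and couple neighboring sites. For even mixtures with a discontinuous static transition at $\b_c$, and $\b<\b_c$ close to $\b_c$, we show that as $N\to\infty$ the Langevin dynamics forgets a Gibbs distributed initial condition at time $\exp(\Theta(N\ell^{d-1}))$, where $\ell=\min\{L,(\b_c-\b)^{-1}\}$. For $d\ge2$ the point-to-set correlation length is of order $(\b_c-\b)^{-1}$. This proves the exponents predicted by the nucleation theory of random first order transitions. The same law governs the lifetime of a state selected at $\b_0\in[\b,\b_c]$ and then heated to $\b$, with $\b_c-\b$ replaced by $\b_c-\b_0+(\b_0-\b)^2$. The barrier exponent thus doubles for the deepest states. Our upper bounds hold at fixed large $N$, uniformly in $L$.
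\end{abstract}

\maketitle

\section{Introduction}

Between their dynamical and static transitions, mean-field spin glasses have the free energy of a liquid and the dynamics of a solid. The theory of random first order transitions asserts that in finite dimension this solid melts through droplets, whose size and nucleation time diverge at the static transition (see \cite{KTW,BB04} and the surveys \cite{BB09,PC}). This work finds the order of both quantities for a lattice of spherical spin glasses.

Specifically, fix $d\ge1$, $L\ge3$, and set $\Lambda:=(\mathbb{Z}/L\mathbb{Z})^d$ and $U:=\{0,\pm e_1,\ldots,\pm e_d\}$. For $f\in\R^\Lambda$ let $(Jf)_i:=|U|^{-1}\sum_{u\in U}f_{i+u}$. A configuration $\bx=(\bx^i)_{i\in\Lambda}$ assigns to each site a point of the sphere $\SN\subset\R^N$ of radius $\sqrt N$. Two configurations have the overlap profile $R=(R_i)_{i\in\Lambda}$ and mean overlap $\bR$, given by
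\[
R_i(\bx,\by):=\frac1N\langle\bx^i,\by^i\rangle,\qquad \bR:=L^{-d}\sum_{i\in\Lambda}R_i .
\]
Fix a non-zero polynomial $\nu(r)=\sum_pb_p^2r^p$, where the sum is over even $p\ge2$. The Hamiltonian is $H=\sum_{i\in\Lambda}H_i$, for independent centered Gaussian fields with
\begin{equation}\label{eq:cov}
\E[H_i(\bx)H_i(\by)]=N\nu\big((JR(\bx,\by))_i\big).
\end{equation}
That is, $H_i(\bx)=\sum_pb_pN^{-(p-1)/2}\langle{\bf G}_i^{(p)},\hat\bx_i^{\otimes p}\rangle$ for standard Gaussian tensors ${\bf G}^{(p)}_i$ and $\hat\bx_i:=|U|^{-1/2}(\bx^{i+u})_{u\in U}$. This is a block version of the spherical Kac model of \cite{F05,FM}, with $N$ in the role of the interaction volume. Writing $d\bx$ for the uniform probability measure, we consider the Gibbs measure and the Langevin generator
\begin{equation}\label{eq:gen}
\mu_\b(d\bx)=Z_\b^{-1}e^{\b H(\bx)}d\bx,\qquad \Delta+\b\langle\nabla H,\nabla\,\cdot\,\rangle ,
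\end{equation}
where $\Delta$ and $\nabla$ are the Laplacian and gradient of $\SN^\Lambda$. The corresponding diffusion $(\bx_t)_{t\ge0}$ is reversible for $\mu_\b$.

The mean-field model is the field $H^{\rm mf}$ of covariance $N\nu(R)$ on a single sphere. Its static and dynamical critical points are
\[
\b_c:=\sup\{\b:g_\b\le0\text{ on }[0,1)\},\qquad \b_{\rm dyn}:=\sup\{\b:g'_\b\le0\text{ on }[0,1)\},
\]
where
\begin{equation}\label{eq:g}
g_\b(r):=\frac12\big[\b^2\nu(r)+r+\log(1-r)\big].
\end{equation}

\begin{defi}\label{def:fo}
We call $\nu$ \emph{discontinuous} if $g_{\b_c}$ vanishes on $(0,1)$ at exactly one point $q_c$, and $g''_{\b_c}$ is negative at both $0$ and $q_c$.
\end{defi}

Every pure model $\nu(r)=r^p$ with even $p\ge4$ is discontinuous (see Appendix \ref{sec:app}).

Dembo and Subag \cite{DS} derive the limit, at times which do not grow with $N$, of the mean-field dynamics started from a Gibbs measure, possibly of another temperature (their $\b$ is half of ours). For $\b\in(\b_{\rm dyn},\b_c)$ they find that the stationary correlation function settles on a positive plateau. For large $p$, and in a part of this range, the plateau is known to last for a time exponential in the number of spins \cite{AMS}. Exponentially small spectral gaps are established in \cite{GJ,BJ}.

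The physical interest in this plateau lies in what becomes of it in finite dimension. The argument of \cite{KTW,BB04} runs as follows. A region of side $n$ gains the entropy $\Sigma n^d$ by leaving its current state, where the complexity $\Sigma$ vanishes linearly at $\b_c$, and pays a surface cost $n^\theta$. States should therefore be defined only up to the \emph{mosaic length} $\ell\asymp\Sigma^{-1/(d-\theta)}$, with a relaxation time $\tau$ such that $\log\tau\asymp\ell^\psi$. The values $\theta=\psi=d/2$ were proposed in \cite{KTW}. Replica computations of critical droplets, for Kac models and related field theories, give instead a barrier of order $\Sigma^{-(d-1)}$, see \cite{F05,F06,DSW}. Also by the replica method, Franz and Montanari \cite{FM} obtain $\ell\asymp\Sigma^{-1}$.

On the rigorous side, Franz and Toninelli \cite{FT04,FT05} show that the free energy of Kac spin glasses converges to its mean-field value, and bound the free energy of two replicas with a prescribed overlap profile. For general discrete spin systems on $\mathbb{Z}^d$, Montanari and Semerjian \cite{MS} prove that $c\ell\le\tau\le\exp(C\ell^d)$. We know of no published proof of either exponent for a $p$-spin model. We show here that $\theta=\psi=d-1$ for \eqref{eq:cov} as $N\to\infty$.

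\subsection{Gibbs distributed $\bx_0$ and the mosaic length}
For $\bx_0$ drawn from $\mu_\b$, set
\[
C_N(t):=\E\,\bR(\bx_0,\bx_t),\qquad \tau_N(a):=\inf\{t\ge0:C_N(t)\le a\},
\]
where $\E$ averages over all the randomness. By reversibility, $C_N$ is non-increasing.

\begin{theo}\label{thm:eq}
Fix a discontinuous $\nu$ and $a\in(0,q_c)$. There exist $\b_1<\b_c$ and $c,C,L_0\in(0,\infty)$ such that for all $\b\in(\b_1,\b_c)$ and $L\ge L_0$,
\begin{equation}\label{eq:main}
c\,\ell^{d-1}\le\liminf_{N\to\infty}\frac{\log\tau_N(a)}N\le\limsup_{N\to\infty}\frac{\log\tau_N(a)}N\le C\,\ell^{d-1},\qquad \ell:=\min\Big\{L,\frac1{\b_c-\b}\Big\}.
\end{equation}
Moreover, $\tau_N(a)\le\exp(CN\ell^{d-1})$ for all $N\ge N_0$, where $N_0$ does not depend on $L$.
\end{theo}

Thus the barrier stops growing with the system once $L$ exceeds $(\b_c-\b)^{-1}$. For such $L$ it remains bounded as $\b\uparrow\b_c$ when $d=1$, has the Vogel--Fulcher form $(\b_c-\b)^{-1}$ when $d=2$, and is of order $(\b_c-\b)^{-2}$ when $d=3$.

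The length $(\b_c-\b)^{-1}$ also has the static meaning proposed in \cite{BB04}. For $B\subset\Lambda$, let $\mu_B^{\bx}$ be $\mu_\b$ conditioned to agree with $\bx$ outside $B$. For a cube $B$ of side $n\le L-2$, draw $\bx$ from $\mu_\b$ and then $\bx'$ from $\mu_B^\bx$. The point-to-set correlation is
\[
p_N(n):=n^{-d}\sum_{i\in B}\E\,R_i(\bx,\bx').
\]

\begin{cor}\label{cor:pts}
Fix $d\ge2$, a discontinuous $\nu$ and $a\in(0,q_c)$. There exist $\b_1<\b_c$ and $c,C\in(0,\infty)$ such that for all $\b\in(\b_1,\b_c)$ and $L\ge(\b_c-\b)^{-1}$,
\[
\liminf_{N\to\infty}p_N(n)\ge a\quad\text{if }n\le\frac c{\b_c-\b},\qquad\qquad\limsup_{N\to\infty}p_N(n)\le a\quad\text{if }n\ge\frac C{\b_c-\b}.
\]
\end{cor}

\subsection{Two temperatures and the lifetime of a state}
As in \cite{DS}, we next draw a reference point $\bxs$ from $\mu_{\b_0}$, while the dynamics runs at $\b$. We take $\b\le\b_0\le\b_c$ with $\b<\b_c$, and set
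\begin{equation}\label{eq:Gamma}
\Gamma:=\b_c-\b_0+(\b_0-\b)^2,\qquad \ell:=\min\{L,\Gamma^{-1}\},
\end{equation}
which agrees with \eqref{eq:main} when $\b_0=\b$. Following \cite{FP}, the \emph{state of $\bxs$ at $\b$} is the measure $\mu_\b$ conditioned on
\[
A^\circ(\bxs):=\big\{\by:\ R_i(\bxs,\by)\ge q_c/2\ \text{ for all }i\big\}.
\]

\begin{theo}\label{thm:two}
Fix a discontinuous $\nu$ and $a\in(0,q_c)$. There exist $\b_1<\b_c$ and $c,C,L_0\in(0,\infty)$ such that the following hold for all $\b\in(\b_1,\b_c)$ and $\b_0\in[\b,\b_c]$.
\newline
(a). There is $N_0$ such that for all $N\ge N_0$, all $L\ge3$ and any initial condition $\bx_0$, which may depend on $(H,\bxs)$,
\[
\E\,\bR(\bxs,\bx_t)\le a\qquad\text{whenever}\quad t\ge\exp(CN\ell^{d-1}).
\]
(b). Fix $L\ge L_0$ and draw $\bx_0$ from the state of $\bxs$ at $\b$. Then, for all large $N$,
\[
\E\,\bR(\bxs,\bx_t)>a\qquad\text{whenever}\quad t\le\exp(cN\ell^{d-1}).
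\]
\end{theo}

At $\b_0=\b_c$ the reference state has zero complexity, and \eqref{eq:Gamma} produces the much larger length $(\b_c-\b)^{-2}$. This length shows up in the spectral gap $\lambda_N$ of \eqref{eq:gen}.

\begin{cor}\label{cor:gap}
For a discontinuous $\nu$ there exist $\b_1<\b_c$ and $c,L_0\in(0,\infty)$ such that for $\b\in(\b_1,\b_c)$ and $L\ge L_0$, with probability tending to one as $N\to\infty$,
\[
\lambda_N\le\exp\big(-cN\min\{L,(\b_c-\b)^{-2}\}^{d-1}\big).
\]
\end{cor}

\begin{remark}[deepest states]
In \cite[Section 5.1.1]{F05}, a replica computation tied to the states of zero complexity gives a barrier of order $(\b_c-\b)^{-(d-2)}$. It is noted there that this is smaller than the barrier found for typical states, contrary to what one expects, and that its dynamical meaning is unclear. By Theorem \ref{thm:two}, the barrier of the states selected at $\b_c$ is in fact of order $(\b_c-\b)^{-2(d-1)}$.
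\end{remark}

\begin{remark}[no transition at $\b_{\rm dyn}$]\label{rem:all}
When $\b_0=\b$, Theorem \ref{thm:two}(a) holds for every even $\nu$, $a>0$ and $\b\in(0,\b_c)$. So at any temperature above the static transition, the mean-field plateau ends within a time that is bounded uniformly in the volume.
\end{remark}

\begin{remark}[what is not proved]
Our lower bounds send $N\to\infty$ at fixed $L$, with constants that do not depend on $L$. We make no such claim when $L\to\infty$ first, where rare regions might speed up the relaxation. The constants $c$ and $C$ do not match. For $\b_0\ne\b$, our lower bound starts from the state of $\bxs$ and not from $\bxs$ itself.
\end{remark}

\subsection{Organization}
Section \ref{sec:red} reduces Theorem \ref{thm:two} and Corollary \ref{cor:gap} to four estimates, and explains the additional difficulty in Theorem \ref{thm:eq}. The estimates on overlap profiles are proved in Section \ref{sec:fp}. Section \ref{sec:ent} proves the estimate on entropy decay, and deduces Corollary \ref{cor:pts} from Theorem \ref{thm:eq}. The proof of that theorem is completed in Section \ref{sec:eq}. Appendix \ref{sec:app} has the computations that involve a single sphere.

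\section{Proof of Theorem \ref{thm:two}: reduction, challenges and key-steps}\label{sec:red}

\subsection{Reduction to static estimates and entropy decay}\label{subsec:red}
Throughout, $\mu:=\mu_\b$. Our static estimates are phrased via the replica symmetric Franz--Parisi function
\begin{equation}\label{eq:Psi}
\Psi(q,r):=\b\b_0\nu(q)-\frac{\b^2}2\nu(r)+\frac{r-q^2}{2(1-r)}+\frac12\log(1-r).
\end{equation}
Note that $\Psi(r,r)=g_\b(r)$ when $\b_0=\b$. Fix $\bar r<1$ so close to one that
\[
\b_c^2\nu(1)+\tfrac12+\tfrac12\log(1-\bar r)\le-1,
\]
and $\bar r>q_c$ if $\nu$ is discontinuous. Given $\gamma\in(0,1]$, define on $[-1,1]$ the continuous functions
\[
r(q):=\min\{\gamma|q|,\bar r\},\qquad h(q):=\Psi(q,r(q)).
\]
Since $r-q^2\le1-r$ for $r\le|q|$, we have that
\begin{equation}\label{eq:h-top}
h(q)\le-1\qquad\text{whenever}\quad\gamma|q|\ge\bar r .
\end{equation}
For a profile $q\in[-1,1]^\Lambda$, with functions applied coordinate-wise, set
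\begin{equation}\label{eq:Phi}
\Phi(q):=\sum_{i\in\Lambda}\Big[h(q_i)-\frac{\b^2}2D_i(q)\Big],\qquad D_i(q):=(J\nu(q))_i-\nu((Jq)_i)\ge0 .
\end{equation}
The Jensen gaps $D_i$ are the source of the surface tension. Our first lemma chooses $\gamma$ so that $h$ is a slightly tilted double well.

\begin{lem}\label{lem:site}
Fix a discontinuous $\nu$ and $\eta\in(0,q_c/8)$. There exist $\b_1\in(\b_c/2,\b_c)$ and $\kappa,c_0,C_0>0$ such that for $\b\in(\b_1,\b_c)$ and $\b_0\in[\b,\b_c]$, the function $\Psi$ has a critical point $(q_\star,r_\star)$ with $q_\star^2<r_\star\le q_\star$ and $|q_\star-q_c|\le\eta/2$. Further, for $\gamma:=r_\star/q_\star$ and $\Sigma:=-\Psi(q_\star,r_\star)$:
\newline
(a). $c_0\Gamma\le\Sigma\le C_0\Gamma$.
\newline
(b). $h\le0$ on $[-1,1]$, $h\le-\Sigma$ on $[\eta,1]$, and $h\le-\Sigma-\kappa$ on $[\eta,1]\setminus(q_c-\eta,q_c+\eta)$.
\newline
(c). At $r=r_\star$,
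\begin{equation}\label{eq:stable}
\b^2\nu''(r)\le(1-r)^{-2},\qquad g_\b(u)\le g_\b(r)+g'_\b(r)(u-r)\quad\forall u\in[r,1).
\end{equation}
\end{lem}

Given $a\in(0,q_c)$, we fix $\eta\in(0,q_c/8)$ so small that
\begin{equation}\label{eq:eta}
4\cdot6^d\eta\le a,\qquad(q_c-\eta)^2\ge2\eta,\qquad\frac{(q_c-4\eta)^2}{q_c+2\eta}>a .
\end{equation}
Unless stated otherwise, $\gamma$ and $\Sigma$ are those of Lemma \ref{lem:site}, and $v:=-\Sigma L^d$. Denoting by $W_k(q)$ the $k$-th smallest coordinate of $q$ and by $\bar q$ the average of its coordinates, consider the sets of profiles
\begin{align*}
A&:=\{q:\max_i|q_i-q_c|\le\eta\},& A^+&:=\{q:\min_iq_i\ge\eta\},\\
S&:=\{q:q_c-2\eta\le W_k(q)\le q_c-\eta\},& T&:=\{q:\bar q\ge q_c+2\eta\}.
\end{align*}
For any set $F$ of profiles we write $F(\bx):=\{\by:R(\bx,\by)\in F\}$. By symmetry, $\by\in F(\bx)$ if and only if $\bx\in F(\by)$.

\begin{prop}\label{prop:fp}
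(a). Fix any even $\nu$, $0<\b\le\b_0\le\b_c$, $\gamma\in(0,1]$ and $\eps>0$. There exist $c_\eps>0$ and $N_0$ such that for all $N\ge N_0$, $L\ge3$ and Borel $F\subset[-1,1]^\Lambda$,
\[
\P\Big(\frac1N\log\mu(F(\bxs))>\sup_F\Phi+\eps L^d\Big)\le e^{-c_\eps NL^d}.
\]
(b). In the setting of Lemma \ref{lem:site}, for fixed $L$ and $\eps>0$, we have that $\P\big(\mu(A(\bxs))\ge e^{N(v-\eps)}\big)\to1$ as $N\to\infty$.
\end{prop}

The set $S$ consists of the profiles in which $k$ sites have begun to melt. For a suitable $k$ it is a nucleation barrier.

\begin{lem}\label{lem:barrier}
In the setting of Lemma \ref{lem:site}, after increasing $\b_1$, there exist $c_1,\kappa_1,L_0>0$, depending only on $(\nu,d,\eta)$, such that:
\newline
(a). $\Phi(q)\le-\eta\Sigma L^d$ whenever $\bar q\ge2\eta$.
\newline
(b). $\Phi\le v$ on $A^+$, and $\Phi\le v-\kappa_1$ on $(A^+\setminus A)\cup T$.
\newline
(c). For $L\ge L_0$ there is an integer $1\le k\le\eta L^d$ such that $\Phi\le v-b$ on $S$, where $b:=c_1\ell^{d-1}$.
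\end{lem}

The last ingredient says that once boxes of side $n$ have had time to equilibrate, the free energy per spin is within $O(1/n)$ of its equilibrium value.

\begin{prop}\label{prop:ent}
Let $\rho_t$ be the law of $\bx_t$ given $(H,\bx_0)$. There is $C=C(\nu,d)$ such that for all $\b\le\b_c$, $1\le n\le L$, $N\ge N_0(n)$, any $\bx_0$ and $t\ge\exp(CNn^{d-1})$,
\[
\E\,\KL(\rho_t|\mu)\le NL^d\Big(\frac Cn\indic_{\{n<L\}}+o_N(1)\Big).
\]
Here $o_N(1)$ may depend on $n$, but not on $L$, $t$ or $\bx_0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:two}]
(a). Let $F=\{q:\bar q\ge2\eta\}$. By Proposition \ref{prop:fp}(a) and Lemma \ref{lem:barrier}(a),
\begin{equation}\label{eq:F}
\mu(F(\bxs))\le\exp(-\eta\Sigma NL^d/2)
\end{equation}
with probability $1-o_N(1)$, uniformly in $L$. Recall that $\rho(E)\log(1/\mu(E))\le\KL(\rho|\mu)+\log2$ for any event $E$ and probability measure $\rho$. Hence, for any random $\rho$,
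\begin{equation}\label{eq:overlap-ent}
\E\int\bR(\bxs,\by)\rho(d\by)\le2\eta+\frac{2\,\E\,\KL(\rho|\mu)}{\eta\Sigma NL^d}+o_N(1).
\end{equation}
Apply this to $\rho_t$, with $n=\min\{L,\lceil C'/\Gamma\rceil\}$ in Proposition \ref{prop:ent}. Since $\Sigma\ge c_0\Gamma$, the right side is at most $3\eta+o_N(1)$ once $C'=C'(\nu,d,\eta)$ is large. Further, $n$ is at most a constant multiple of $\ell$, and takes only finitely many values as $L$ varies. This proves (a).

As for Remark \ref{rem:all}, if $\b_0=\b<\b_c$ then
\[
g_\b(r)=\frac{\b^2}{\b_c^2}g_{\b_c}(r)+\Big(1-\frac{\b^2}{\b_c^2}\Big)g_0(r)\le-\frac{\b_c-\b}{4\b_c}r^2 .
\]
With $\gamma=1$ and \eqref{eq:h-top}, we get that $h\le0$, and $h\le-\Sigma'$ on $[\eta,1]$ for $\Sigma':=(\b_c-\b)\eta^2/(4\b_c)$. These are the only properties of $h$ used in Lemma \ref{lem:barrier}(a), so the preceding argument applies with $\Sigma'$ in place of $\Sigma$.

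\smallskip\noindent
(b). Let $\chi$ be the continuous function which is zero on $(-\infty,q_c-2\eta]$, one on $[q_c-\eta,\infty)$ and linear in between. Set $\varphi_\bx(\by):=\chi(W_k(R(\bx,\by)))$, for $k$ of Lemma \ref{lem:barrier}(c). Then $\varphi_\bx=1$ on $A(\bx)$. If $\varphi_\bx(\by)>0$, then fewer than $\eta L^d$ sites have $R_i(\bx,\by)\le q_c-2\eta$, so
\begin{equation}\label{eq:phi-pos}
\varphi_\bx(\by)>0\quad\Longrightarrow\quad\bR(\bx,\by)\ge q_c-4\eta .
\end{equation}
The function $\varphi_\bx$ is $\eta^{-1}$-Lipschitz and locally constant outside $S(\bx)$. Let $P_t$ be the semigroup of \eqref{eq:gen} and $\Ea(f):=\int|\nabla f|^2d\mu$. As $(1-e^{-u})^2\le u$ for $u\ge0$, the spectral theorem gives
\begin{equation}\label{eq:phi-slow}
\|\varphi_\bx-P_t\varphi_\bx\|^2_{L^2(\mu)}\le t\,\Ea(\varphi_\bx)\le t\,\eta^{-2}\mu(S(\bx)).
\end{equation}
Since $A(\bxs)\subset A^\circ(\bxs)\subset A^+(\bxs)$, it follows by Cauchy--Schwarz that
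\[
\E\big[1-\varphi_{\bxs}(\bx_t)\,\big|\,H,\bxs\big]\le\frac{\mu((A^+\setminus A)(\bxs))}{\mu(A(\bxs))}+\frac1\eta\Big(\frac{t\,\mu(S(\bxs))}{\mu(A(\bxs))}\Big)^{1/2}.
\]
By Proposition \ref{prop:fp} and Lemma \ref{lem:barrier}, the right side tends to zero in probability, uniformly over $t\le e^{Nb/2}$. We conclude by \eqref{eq:phi-pos}, since \eqref{eq:eta} implies that $q_c-4\eta>a$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Take $\b_0=\b_c$. By \eqref{eq:F} and \eqref{eq:phi-pos}, with probability tending to one $\mu(\varphi_{\bxs}=0)\ge\frac12$, and then $\Var_\mu(\varphi_{\bxs})\ge\frac12\mu(A(\bxs))$. Consequently, $\lambda_N\le2\eta^{-2}\mu(S(\bxs))/\mu(A(\bxs))$, which is at most $e^{-Nb/2}$ with probability tending to one.
\end{proof}

\subsection{Proof of Theorem \ref{thm:eq}: challenges and key-steps}
The upper bound in Theorem \ref{thm:eq} is the case $\b_0=\b$, $\bx_0=\bxs$ of Theorem \ref{thm:two}(a). For the lower bounds, the difficulty is that the barrier $b$ does not grow with $L$, whereas every free energy involved is of order $L^d$. This has two consequences.

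First, no error per site can be tolerated at the bottom of the well. For this reason the two parts of Proposition \ref{prop:fp} must match exactly at the constant profile $q_\star$, which dictates our choice of $\gamma$. At all other profiles an upper bound is enough, so we never have to resolve the replica symmetry breaking that may occur at an interface.

Second, \eqref{eq:phi-slow} controls the dynamics from most points of $A(\bx)$, but says nothing about a start at $\bx$ itself. The law at time one from such a start has density of order $e^{CNL^d}$, which overwhelms the barrier. In Section \ref{sec:eq} we therefore exchange roles. Given the initial condition $\by$, we draw an auxiliary reference point $\bx$ from $\mu(\,\cdot\,|A(\by))$. We must then show that $\bx$ is typical, although this sampling could in principle favor the rare points whose states are unusually heavy. We rule this out by a covering argument, based on Ramsey's theorem.

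\subsection{Notational conventions}
Constants $c,C$ may change from line to line, and depend only on $(\nu,d,a)$. We set $\bZ_\b:=Z_\b/\E Z_\b$, where $\log\E Z_\b=\b^2\nu(1)NL^d/2$. A \emph{rectangle} is a product of $d$ arcs of $\mathbb{Z}/L\mathbb{Z}$, and the whole cycle counts as an arc. For $B\subset\Lambda$, the terms $H_i$ that depend on the spins in $B$ are those with $i\in B^+:=B+U$. Finally, let
\[
M_i:=\sup_\bx\big\{N^{-1}|H_i(\bx)|+N^{-1/2}|\nabla H_i(\bx)|\big\}.
\]
Bounding the injective norms of the ${\bf G}_i^{(p)}$ by a net argument and Gaussian concentration, we have for some $K=K(\nu,d)$ that
\begin{equation}\label{eq:M}
\P(M_i>K+u)\le e^{-cN(1+u^2)},\qquad\forall u\ge0 .
\end{equation}

\section{Overlap profiles: free energy and the nucleation barrier}\label{sec:fp}

We use the planted model, as in \cite{AC,AMS}, together with interpolations of the type found in \cite{Gue,FT04,FT05}. Recall that for independent centered Gaussian fields $X_0,X_1$ of covariances $K_0,K_1$, and any finite measure $m$,
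\begin{equation}\label{eq:interp}
\frac d{dt}\E\log\int e^{\sqrt tX_1+\sqrt{1-t}X_0}dm=\frac12\E\big\langle(K_1-K_0)(\by,\by)-(K_1-K_0)(\by,\by')\big\rangle_t ,
\end{equation}
where $\by,\by'$ are independent samples from the interpolating Gibbs measure. Also, by Gaussian concentration, $\log\int e^{\b H}dm$ deviates from its mean by more than $\eps NL^d$ with probability at most $2\exp(-\eps^2NL^d/(2\b^2\nu(1)))$.

\begin{proof}[Proof of Proposition \ref{prop:fp}]
\emph{Step 1: decoupling.} By convexity, $\sum_i\nu((JR)_i)\le\sum_i\nu(R_i)$, with equality at $R\equiv1$. Thus \eqref{eq:interp} yields, for sets $E_i\subset\SN$ of positive measure,
\begin{equation}\label{eq:decouple}
\E\log\int_{\prod_iE_i}e^{\b H}d\by\ge\sum_{i\in\Lambda}\E\log\int_{E_i}e^{\b H^{\rm mf}}d\by^i .
\end{equation}
For $\b\le\b_c$, Lemma \ref{lem:band} applies at $q=r=0$ and gives $\E\log\bZ_\b\ge-o(N)L^d$, uniformly in $L$. By concentration, for every $\eps>0$, some $c_\eps>0$ and all $N\ge N_0(\eps)$,
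\begin{equation}\label{eq:Z}
\P(\bZ_\b\le e^{-\eps NL^d})\le e^{-c_\eps NL^d}.
\end{equation}
The same holds at $\b_0$.

\smallskip\noindent
\emph{Step 2: planting.} Under $\P^{\rm pl}$, let $\bxs$ be uniform and
\begin{equation}\label{eq:planted}
H(\by)=G(\by)+\b_0N\sum_i\nu\big((JR(\bxs,\by))_i\big),
\end{equation}
where $G$ is independent of $\bxs$ and has the original law of $H$. By the Cameron--Martin formula, the law of $(H,\bxs)$ under $\P^{\rm pl}$ has density $\bZ_{\b_0}$ with respect to its law under $\P$. Hence, for any event $E$ and $\eps'>0$,
\[
\P(E)\le\P(\bZ_{\b_0}\le e^{-\eps'NL^d})+e^{\eps'NL^d}\P^{\rm pl}(E).
\]
By \eqref{eq:Z}, an event whose $\P^{\rm pl}$-probability is exponentially small in $NL^d$ thus has exponentially small $\P$-probability as well. Now write
\[
\mu(F(\bxs))=\frac{Y(F)}{\bZ_\b},\qquad Y(F):=\frac1{\E Z_\b}\int_{F(\bxs)}e^{\b H}d\by .
\]
Under $\P$, the factor $\bZ_\b$ is bounded below by \eqref{eq:Z} and above by Markov's inequality. It therefore suffices to estimate $Y(F)$ under $\P^{\rm pl}$, for a fixed $\bxs$, with exponentially small failure probability.

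\smallskip\noindent
\emph{Step 3: interpolation.} Fix a profile $q$, and set
\[
r_i:=r(q_i),\qquad\lambda_i:=\frac{q_i}{1-r_i},\qquad\alpha:=\b^2J\nu'(Jr).
\]
These are bounded uniformly in $q$. Let $m(d\by):=\exp(\sum_i\lambda_i\langle\bxs^i,\by^i\rangle)d\by$. Apply \eqref{eq:interp} with $X_1=\b G$ and $X_0(\by)=\sum_i\sqrt{\alpha_i}\langle{\bf g}^i,\by^i\rangle$, for independent standard Gaussian vectors ${\bf g}^i$. Since $J$ is symmetric,
\[
K_1-K_0=\b^2N\sum_i\big[\nu((JR)_i)-\nu'((Jr)_i)(JR)_i\big].
\]
By convexity this is minimal at $R=r$, whence
\begin{equation}\label{eq:guerra}
\E\log\int e^{\b G}dm\le\log\E Z_\b-\frac N2\sum_i\big[\b^2\nu((Jr)_i)+\alpha_i(1-r_i)\big]+\sum_i\E\log\int_{\SN}e^{\langle{\bf h}^i,\by^i\rangle}d\by^i .
\end{equation}
Here ${\bf h}^i:=\sqrt{\alpha_i}\,{\bf g}^i+\lambda_i\bxs^i$, so $\E|{\bf h}^i|^2=N(\alpha_i+\lambda_i^2)$.

The cosine $s$ of the angle between ${\bf h}^i$ and a uniform point of $\SN$ has density at most $\sqrt N(1-s^2)^{(N-3)/2}$. We use the tangent line bound
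\[
\log(1-s^2)\le\log(1-r_i)+\frac{r_i-s^2}{1-r_i}
\]
and maximize the resulting quadratic in $s$. This bounds the $i$-th term of the last sum in \eqref{eq:guerra} by
\[
\frac N2\Big[(\alpha_i+\lambda_i^2)(1-r_i)+\frac{r_i}{1-r_i}+\log(1-r_i)\Big]+C\log N .
\]

Let $O$ be a set of profiles within sup-distance $\delta$ of $q$. On $O(\bxs)$, both the last term of \eqref{eq:planted} and $\log(dm/d\by)$ are within $C\delta NL^d$ of their values at the profile $q$. Since $\frac12\lambda_i^2(1-r_i)-\lambda_iq_i=-q_i^2/(2(1-r_i))$, we deduce that $N^{-1}\E^{\rm pl}\log Y(O)$ is at most $CL^d(\delta+N^{-1}\log N)$ plus
\begin{multline}\label{eq:cell}
\sum_i\Big[\b\b_0\nu((Jq)_i)-\frac{\b^2}2\nu((Jr)_i)+\frac{r_i-q_i^2}{2(1-r_i)}+\frac12\log(1-r_i)\Big]\\
=\sum_i\Big[h(q_i)-\b\b_0D_i(q)+\frac{\b^2}2D_i(r)\Big].
\end{multline}

We claim that $D_i(r)\le D_i(\gamma|q|)\le D_i(|q|)\le D_i(q)$. The last inequality holds because $\nu$ is even and increasing on $[0,1]$. The middle one holds for each monomial of $\nu$. For the first, set $\omega(u,w):=\int_w^u(u-s)\nu''(s)ds$. Then $D_i(f)=\min_w(J\omega(f,w))_i$, and $\omega(u\wedge\bar r,w\wedge\bar r)\le\omega(u,w)$, which proves the claim. As $\b_0\ge\b$, it follows that \eqref{eq:cell} is at most $\Phi(q)$.

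\smallskip\noindent
\emph{Step 4: proof of (a).} Partition $[-1,1]^\Lambda$ into at most $(3/\delta)^{L^d}$ cubes of side at most $\delta$. For each cube $O$ that meets $F$, apply Step 3 with some $q\in O\cap F$. For small $\delta=\delta(\eps)$ and large $N$, concentration and a union bound give
\[
\frac1N\log Y(F)\le\sup_F\Phi+\frac\eps2L^d
\]
outside an event whose $\P^{\rm pl}$-probability is exponentially small in $NL^d$. None of the constants depends on $L$ or $F$, so Step 2 yields (a).

\smallskip\noindent
\emph{Step 5: proof of (b).} For $\delta<\eta/2$, the cube $O=[q_\star-\delta,q_\star+\delta]^\Lambda$ is contained in $A$. On $O(\bxs)$, the last term of \eqref{eq:planted} is at least $NL^d(\b_0\nu(q_\star)-C\delta)$. We apply \eqref{eq:decouple} to $G$, followed by Lemma \ref{lem:band} at $(q_\star,r_\star)$, whose hypotheses hold by Lemma \ref{lem:site}. Letting $\delta\to0$, we get
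\[
\liminf_{N\to\infty}\frac1N\E^{\rm pl}\log Y(A)\ge L^d\Psi(q_\star,r_\star)=v .
\]
Concentration and Step 2 complete the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:barrier}]
We use Lemma \ref{lem:site}(b) and $D_i\ge0$ throughout.

\noindent
(a). If $\bar q\ge2\eta$, then at least $\eta L^d$ sites have $q_i\ge\eta$. Each of them contributes at most $-\Sigma$ to $\Phi$, and the others contribute at most zero.

\noindent
(b). On $A^+$ every site contributes at most $-\Sigma$, and on $A^+\setminus A$ some site contributes at most $-\Sigma-\kappa$. On $T$, at least $\eta L^d$ sites have $q_i>q_c+\eta$, so $\Phi\le-\kappa\eta L^d$. Increasing $\b_1$ so that $\Sigma\le\kappa\eta/2$, we may take $\kappa_1=\kappa\eta/2$.

\noindent
(c). Let $q\in S$, and let $V$ be a set of $k$ sites carrying the $k$ smallest coordinates of $q$. Then $q_i\le q_c-\eta$ on $V$ and $q_i\ge q_c-2\eta$ outside $V$. Let $\partial V$ be the set of $i\in V$ that have a neighbor $j\notin V$. For $i\in\partial V$ there are two cases. If $q_i\ge\eta$, then $h(q_i)\le-\kappa$. Otherwise $q_j-q_i\ge q_c-3\eta$, and $D_i(q)$ is bounded below by a positive constant, by compactness and the strict convexity of $\nu$ on $[-1,1]$. So each $i\in\partial V$ contributes at most $-\kappa'$ to $\Phi$, for some $\kappa'=\kappa'(\nu,d,\eta)>0$. Each site outside $V$ contributes at most $-\Sigma$, and therefore
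\[
\Phi(q)\le v+\Sigma k-\kappa'|\partial V| .
\]
For $k\le L^d/2$, the isoperimetric inequality of the grid \cite{BL} gives $|\partial V|\ge c_dk^{1-1/d}$. Choose $\vartheta>0$ such that $\vartheta^d\le\eta$ and $C_0\vartheta\le\kappa'c_d/2$, and set $k:=\lfloor(\vartheta\ell)^d\rfloor$. Taking $L_0\ge1/\vartheta$ and increasing $\b_1$, we have $\vartheta\ell\ge1$, hence $k\ge\max\{1,(\vartheta\ell)^d/2\}$. Since $\Sigma\le C_0/\ell$, also $\Sigma k\le C_0\vartheta k^{1-1/d}$. Consequently,
\[
\Phi(q)\le v-\tfrac12\kappa'c_dk^{1-1/d}\le v-c_1\ell^{d-1}.\qedhere
\]
\end{proof}

\section{Relaxation in boxes, entropy decay and the mosaic length}\label{sec:ent}

We start by adapting to spheres the classical canonical path bound of surface order (cf. \cite{Mar}). Call a rectangle $B$ \emph{good} if $M_i\le K$ for all $i\in B^+$, and write $\nabla_B$ for the gradient in the spins of $B$.

\begin{lem}\label{lem:box}
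Let $\b\le\b_c$, let $B$ be a rectangle with sides at most $n$, and let $m=\mu_B^\bx$ for some $\bx$. Then, for all smooth $f$ and $N\ge3$,
\begin{equation}\label{eq:dlsi}
\Ent_m(f^2)\le C\int|\nabla_Bf|^2dm+CN\sum_{i\in B^+}(1+M_i^2)\int f^2dm .
\end{equation}
If $B$ is good and $N\ge N_0(n)$, then also
\begin{equation}\label{eq:pi}
\max\{\Var_m(f),\Ent_m(f^2)\}\le t_n\int|\nabla_Bf|^2dm,\qquad t_n:=\exp(CNn^{d-1}).
\end{equation}
\end{lem}

\begin{proof}
By the Bakry--\'Emery criterion, the uniform measure on $\SN^B$ satisfies the Poincar\'e and logarithmic Sobolev inequalities with absolute constants \cite{BGL}. Write $dm=e^wd\by$. Both $|w|$ and $|\nabla_Bw|^2$ are at most $CN\sum_{i\in B^+}(1+M_i^2)$. Applying the logarithmic Sobolev inequality to $fe^{w/2}$ gives \eqref{eq:dlsi}.

Now let $B$ be good, and order its sites lexicographically. Let $\by,\by'$ be independent samples from $m$. For $0\le j\le|B|$, let $(\bz_j,\bz'_j)$ be obtained from $(\by,\by')$ by swapping the spins at the first $j$ sites. Then
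\begin{equation}\label{eq:path}
\Var_m(f)=\frac12E\big[(f(\by)-f(\by'))^2\big]\le\frac{|B|}2\sum_{j=1}^{|B|}E\big[(f(\bz_{j-1})-f(\bz_j))^2\big],
\end{equation}
where $E$ averages over $(\by,\by')$.

An initial segment $I$ of the lexicographic order is a union of at most $d$ rectangles. So at most $Cn^{d-1}$ of the sets $i+U$ meet both $I$ and its complement, and only these terms of $H(\by)+H(\by')$ change under the swap. The swap preserves the uniform measure. Hence the law of $(\bz_{j-1},\bz'_{j-1})$ has density at most $e^{CNn^{d-1}}$ with respect to $m\otimes m$.

Next, $\bz_j$ is obtained from $\bz_{j-1}$ by giving site $j$ the spin it has in $\bz'_{j-1}$. Under $m$, the conditional law of one spin given all others has density in $[e^{-CN},e^{CN}]$, and so does its marginal law. By the Poincar\'e inequality of $\SN$, the $j$-th summand in \eqref{eq:path} is therefore at most $e^{CNn^{d-1}}\int|\nabla_{\{j\}}f|^2dm$. This gives the bound on the variance.

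The bound on the entropy follows from it and \eqref{eq:dlsi}, by Rothaus' inequality $\Ent_m(f^2)\le\Ent_m((f-\int fdm)^2)+2\Var_m(f)$, see \cite{BGL}. Factors polynomial in $n$ and $N$ are absorbed in $t_n$ once $N\ge N_0(n)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ent}]
The argument is a quantitative form of Holley's free energy method \cite{Hol}. Cut each of the $d$ cycles into $\lceil L/n\rceil$ arcs of length at most $n$, thereby partitioning $\Lambda$ into rectangles $B$. Let $I$ be the set of $i$ for which $i+U$ meets more than one rectangle, so that $|I|\le CL^dn^{-1}\indic_{\{n<L\}}$. Removing the terms $H_i$, $i\in I$, turns $\mu$ into a product measure $\tilde\mu=\bigotimes_B\tilde\mu_B$.

Let $\rho$ be a probability measure with a smooth positive density, and let $\rho_B^\bx$ be its conditional law given the spins outside $B$. By tensorization of entropy,
\[
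\KL(\rho|\tilde\mu)\le\sum_B\int\KL(\rho_B^\bx|\tilde\mu_B)\rho(d\bx).
\]
Further,
\[
\Big|\log\frac{d\mu}{d\tilde\mu}\Big|\le2\b N\sum_{i\in I}M_i,\qquad\Big|\log\frac{d\mu_B^\bx}{d\tilde\mu_B}\Big|\le2\b N\sum_{i\in I\cap B^+}M_i ,
\]
and each $i$ lies in at most $|U|$ of the sets $B^+$. Hence
\[
\KL(\rho|\mu)\le\sum_B\int\KL(\rho_B^\bx|\mu_B^\bx)\rho(d\bx)+CN\sum_{i\in I}M_i .
\]
We use \eqref{eq:pi} on the good rectangles and \eqref{eq:dlsi} on the others, to arrive at
\begin{equation}\label{eq:global}
\KL(\rho|\mu)\le t_n\,\Ea\Big(\sqrt{\frac{d\rho}{d\mu}}\Big)+\Xi,\qquad\Xi:=CN\Big[\sum_{i\in I}M_i+\sum_{B\text{ not good}}\ \sum_{i\in B^+}(1+M_i^2)\Big].
\end{equation}
By \eqref{eq:M}, $\E\,\Xi\le NL^d(Cn^{-1}\indic_{\{n<L\}}+o_N(1))$. Since $\frac d{dt}\KL(\rho_t|\mu)=-4\,\Ea(\sqrt{d\rho_t/d\mu})$, Gronwall's lemma and \eqref{eq:global} give
\begin{equation}\label{eq:gronwall}
\KL(\rho_t|\mu)\le\Xi+e^{-(t-1)/t_n}\KL(\rho_1|\mu),\qquad\forall t\ge1 .
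\end{equation}

It remains to bound $\KL(\rho_1|\mu)$. Let $\rho_1^0$ be the law at time one of the diffusion with $\b=0$ and the same starting point. By Girsanov's theorem, $\KL(\rho_1|\rho_1^0)\le\frac{\b^2}4\sup|\nabla H|^2$. The sphere $\SN$ has non-negative Ricci curvature and diameter $\pi\sqrt N$. By the dimension-free Harnack inequality \cite{Wang}, its heat kernel at time one is thus at most $e^{CN}$. Therefore
\[
\KL(\rho_1|\mu)\le\KL(\rho_1|\rho_1^0)+\sup\log\frac{d\rho_1^0}{d\mu}\le CN\sum_i(1+M_i^2),
\]
whose mean is at most $CNL^d$. Taking $t\ge1+Nt_n$ in \eqref{eq:gronwall} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pts}]
\emph{Large cubes.} In each cycle, place $\lfloor L/(n+2)\rfloor$ arcs of length $n$, each followed by a gap of two sites. What remains forms one shorter, possibly empty, arc and a last gap of at most two sites (exactly two if that arc is non-empty). Let $V$ be the set of sites that have some coordinate in a gap, so $|V|\le CL^d/n$. The cubes of side $n$ in $\Lambda\setminus V$ cover at least the fraction $6^{-d}$ of $\Lambda$.

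Draw $\bxs$ from $\mu$, then $\bx'$ from $\mu^{\bxs}_{\Lambda\setminus V}$, and then $\bx''$ from $\mu_V^{\bx'}$. On each of our cubes $B$, the configuration $\bx'$ has the law $\mu_B^{\bxs}$. Also $\E R_i(\bxs,\bx')\ge0$ for every $i$, since $\bxs$ and $\bx'$ are conditionally i.i.d. given $H$ and the spins in $V$. Hence
\[
6^{-d}p_N(n)\le\E\,\bR(\bxs,\bx'')+C/n .
\]
Changing the spins in $V$ changes the conditional density of the other spins by a factor of at most $\exp(4\b N\sum_{i\in V^+}M_i)$. This factor thus bounds the density, with respect to $\mu$, of the law $\rho$ of $\bx''$ given $(H,\bxs)$. So $\E\,\KL(\rho|\mu)\le CNL^d/n$, and \eqref{eq:overlap-ent} at $\b_0=\b$ gives
\[
6^{-d}p_N(n)\le2\eta+\frac C{n(\b_c-\b)}+o_N(1).
\]
By \eqref{eq:eta}, the second claim follows.

\smallskip\noindent
\emph{Small cubes.} We use an inequality between length and time, in the spirit of \cite{MS}. Suppose the cube $B$ is good, and fix $i\in B$. In $L^2(\mu;\R^N)$, let $f(\bx):=\bx^i/\sqrt N$ and $u:=P_tf$, and let $\Pi$ be the conditional expectation given the spins outside $B$. By the spectral theorem, $\|u\|^2\le\langle f,u\rangle$ and $\Ea(u)\le1/t$. By \eqref{eq:pi}, $\|u-\Pi u\|^2\le t_n/t$. Thus
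\[
\langle f,u\rangle\le\|\Pi f\|\,\|u\|+\|u-\Pi u\|\le\tfrac12\|\Pi f\|^2+\tfrac12\langle f,u\rangle+\sqrt{t_n/t}.
\]
Average over $i\in B$ and over $H$. By translation invariance and \eqref{eq:M},
\[
C_N(t)\le p_N(n)+2\sqrt{t_n/t}+o_N(1).
\]
Take $t=Nt_n$. Since $d\ge2$, if $n(\b_c-\b)$ is small enough then $t<\tau_N(a)$ for all large $N$, by Theorem \ref{thm:eq}. The first claim follows.
\end{proof}

\section{Confinement from a Gibbs sample: the lower bound in Theorem \ref{thm:eq}}\label{sec:eq}

In this section $\b_0=\b$ and $L\ge L_0$ are fixed. We begin with a deterministic covering property.

\begin{lem}\label{lem:cover}
There is $n_0=n_0(L,d,\eta)$ such that for every $N$, every configuration $\bx$ and every set of configurations $\Ga$, the set $A(\bx)\cap\Ga$ is covered by at most $n_0$ sets $A^+(\by)$ with $\by\in\Ga$.
\end{lem}

\begin{proof}
Choose points $\by_1,\by_2,\ldots$ of $A(\bx)\cap\Ga$, for as long as possible, such that $\by_l\notin A^+(\by_j)$ for all $j<l$. Color each pair $\{j,l\}$ by a site $i$ at which $R_i(\by_j,\by_l)<\eta$. Suppose all pairs among some $s$ of these points have the color $i$, and let ${\bf m}\in\R^N$ be the average of their spins at $i$. By Cauchy--Schwarz,
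\[
(q_c-\eta)^2\le N^{-2}\langle{\bf m},\bx^i\rangle^2\le N^{-1}|{\bf m}|^2\le\eta+1/s .
\]
So $s\le1/\eta$, by \eqref{eq:eta}. By Ramsey's theorem with $L^d$ colors, the sequence ends after at most $n_0(L,d,\eta)$ points. When it ends, the sets $A^+(\by_j)$ cover $A(\bx)\cap\Ga$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:eq}]
Define the random set of bad reference points
\[
\Ba:=\big\{\bx:\ \mu(S(\bx))>e^{N(v-3b/4)}\ \text{ or }\ \mu(T(\bx))>e^{N(v-\kappa_1/2)}\big\}.
\]
By Proposition \ref{prop:fp}(a) and Lemma \ref{lem:barrier}, $\E\mu(\Ba)\le e^{-c_2N}$ for some $c_2>0$ and all large $N$. Only now do we fix $\eps:=\frac1{10}\min\{c_2,\kappa_1,b\}$, and set
\[
\Ga:=\big\{\by:\ \mu(A(\by))\ge e^{N(v-\eps)},\ \ \mu(A^+(\by))\le e^{N(v+\eps)}\big\}.
\]
By Proposition \ref{prop:fp} and Lemma \ref{lem:barrier}(b), $\E\mu(\Ga)\to1$. By Lemma \ref{lem:cover}, for \emph{every} $\bx$, typical or not,
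\begin{equation}\label{eq:cover}
\mu(A(\bx)\cap\Ga)\le n_0e^{N(v+\eps)}.
\end{equation}

Consider the measure of total mass $\mu(\Ga)$ on triples of configurations,
\[
\pi(d\by,d\bx,d\bx'):=\indic_\Ga(\by)\,\mu(d\by)\,\mu(d\bx|A(\by))\,\mu(d\bx'|A(\by)).
\]
Recall that $\bx\in A(\by)$ if and only if $\by\in A(\bx)$. Integrating first over $\by$ and using \eqref{eq:cover}, we find that
\begin{align}
\pi(\bx\in\Ba)&\le e^{-N(v-\eps)}\int_\Ba\mu(A(\bx)\cap\Ga)\,\mu(d\bx)\le n_0e^{2\eps N}\mu(\Ba),\label{eq:pi1}\\
\pi(\bx\notin\Ba,\ \bx'\in T(\bx))&\le e^{-2N(v-\eps)}\int_{\Ba^c}\mu(T(\bx))\,\mu(A(\bx)\cap\Ga)\,\mu(d\bx)\le n_0e^{N(3\eps-\kappa_1/2)}.\label{eq:pi2}
\end{align}
Set $s:=e^{Nb/2}$. Since $\varphi_\bx=1$ on $A(\bx)$, we get from \eqref{eq:phi-slow} that
\begin{equation}\label{eq:pi3}
\int\indic_{\{\bx\notin\Ba\}}\big(1-P_s\varphi_\bx(\by)\big)^2d\pi\le e^{-N(v-\eps)}\sup_{\bx\notin\Ba}\|\varphi_\bx-P_s\varphi_\bx\|^2_{L^2(\mu)}\le\eta^{-2}e^{N(\eps-b/4)}.
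\end{equation}
By our choice of $\eps$, the expectations of \eqref{eq:pi1}--\eqref{eq:pi3} all tend to zero.

Extend $\bR$ to an inner product on $(\R^N)^\Lambda$, and set
\[
{\bf m}(\by):=\indic_\Ga(\by)\int\bx\,\mu(d\bx|A(\by)),\qquad{\bf u}(\by):=\E[\bx_s\,|\,H,\bx_0=\by].
\]
By \eqref{eq:phi-pos}, we have $\bR(\bx,{\bf u}(\by))\ge q_c-4\eta-2(1-P_s\varphi_\bx(\by))$. Hence \eqref{eq:pi1} and \eqref{eq:pi3} yield
\[
\E\int\bR({\bf m},{\bf u})d\mu=\E\int\bR(\bx,{\bf u}(\by))d\pi\ge q_c-4\eta-o_N(1).
\]
Similarly, \eqref{eq:pi1} and \eqref{eq:pi2} yield
\[
\E\int\bR({\bf m},{\bf m})d\mu=\E\int\bR(\bx,\bx')d\pi\le q_c+2\eta+o_N(1).
\]
By reversibility, $C_N(2s)=\E\int\bR({\bf u},{\bf u})d\mu$. So by Cauchy--Schwarz and \eqref{eq:eta},
\[
\liminf_{N\to\infty}C_N(2s)\ge\frac{(q_c-4\eta)^2}{q_c+2\eta}>a .
\]
As $C_N$ is non-increasing, $\tau_N(a)\ge\exp(c_1N\ell^{d-1}/2)$ for all large $N$.
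\end{proof}

\appendix
\section{A single sphere: band free energy and proof of Lemma \ref{lem:site}}\label{sec:app}

We first check Definition \ref{def:fo} for $\nu(r)=r^p$, $p\ge4$. Here $g_\b(r)=\frac12r^p(\b^2-w(r))$, where $w(r):=\sum_{j\ge2}r^{j-p}/j$. As a function of $\log r$, $w$ has a positive second derivative, and it tends to infinity at both ends of $(0,1)$. It therefore has a unique minimizer $q_c$, which is non-degenerate, and $\b_c^2=w(q_c)$. Also $g''_\b(0)=-\frac12$. So $\nu$ is discontinuous.

Next, recall the Crisanti--Sommers formula \cite{Tal,Chen}. Let $\tilde\nu$ be a polynomial with non-negative coefficients and $\tilde\nu(0)=0$, possibly with a linear term. Let $\tilde H$ be a centered Gaussian field on $\SN$ of covariance $N\tilde\nu(R)$. Then $N^{-1}\E\log\int e^{\tilde H}d\by$ converges to the infimum of
\[
\mathcal P(\zeta):=\frac12\Big[\int_0^1\tilde\nu'(s)\zeta(s)ds+\int_0^{\hat s}\frac{ds}{\chi_\zeta(s)}+\log(1-\hat s)\Big],\qquad\chi_\zeta(s):=\int_s^1\zeta(u)du,
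\]
over the distribution functions $\zeta$ on $[0,1]$ such that $\zeta(\hat s)=1$ for some $\hat s<1$. We shall also need the derivatives
\begin{equation}\label{eq:dPsi}
\partial_q\Psi=\b\b_0\nu'(q)-\frac q{1-r},\qquad2\partial_r\Psi=\frac{r-q^2}{(1-r)^2}-\b^2\nu'(r).
\end{equation}

\begin{lem}\label{lem:band}
Suppose that $0\le q<1$ and $q^2\le r<1$ satisfy $\partial_r\Psi(q,r)=0$ and \eqref{eq:stable}. Then, for non-random $\bx\in\SN$ and any $\delta>0$,
\[
\liminf_{N\to\infty}\frac1N\E\log\int_{\{|R(\bx,\by)-q|\le\delta\}}e^{\b H^{\rm mf}(\by)}d\by\ge\frac{\b^2}2\big[\nu(1)-\nu(r)\big]+\frac{r-q^2}{2(1-r)}+\frac12\log(1-r).
\]
\end{lem}

\begin{proof}
The left side increases with $\delta$, so we may let $\delta\to0$. The band has measure at least $(1-q^2)^{N/2}e^{-o(N)}$. It is a union of slices $\{R(\bx,\by)=q'\}$, each of which is a sphere. On such a slice, $H^{\rm mf}$ has covariance $N\nu(q'^2+(1-q'^2)s)$, where $s$ is the overlap within the slice. By \eqref{eq:interp}, replacing $q'$ by $q$ changes the expected free energy of the slice by $O(\delta N)$. The constant term of the covariance does not affect this expectation. By Jensen's inequality in $q'$, the left side is thus at least $\frac12\log(1-q^2)+\inf\mathcal P$, for
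\[
\tilde\nu(s):=\b^2\big[\nu(q^2+(1-q^2)s)-\nu(q^2)\big].
\]

Let $s_\star:=(r-q^2)/(1-q^2)$ and $\zeta_\star:=\indic_{[s_\star,1]}$. A direct computation shows that $\frac12\log(1-q^2)+\mathcal P(\zeta_\star)$ equals the claimed bound. It remains to show that $\zeta_\star$ minimizes $\mathcal P$. Let $f$ be a primitive of $\tilde\nu'(s)-\int_0^s\chi_{\zeta_\star}^{-2}$. By the convexity of $\chi\mapsto1/\chi$ and Fubini's theorem,
\[
2\big(\mathcal P(\zeta)-\mathcal P(\zeta_\star)\big)\ge\int_0^1f'(s)(\zeta-\zeta_\star)(s)ds=f(s_\star)-\int fd\zeta .
\]
It thus suffices that $f$ be maximal at $s_\star$. In terms of $u=q^2+(1-q^2)s$, and using $\partial_r\Psi=0$,
\[
\frac{f'(s)}{1-q^2}=\begin{cases}\b^2(\nu'(u)-\nu'(r))+(r-u)(1-r)^{-2},&u\le r,\\ 2\big(g'_\b(u)-g'_\b(r)\big),&u\ge r .\end{cases}
\]
As $\nu''$ is non-decreasing on $[0,1]$, the first part of \eqref{eq:stable} gives $f'\ge0$ on $[0,s_\star]$. Its second part gives $f\le f(s_\star)$ on $[s_\star,1)$.
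\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:site}]
By \eqref{eq:dPsi}, when $\b_0=\b$ every critical point $r$ of $g_\b$ yields a critical point $(r,r)$ of $\Psi$. Consider the positive constants
\[
\lambda:=-2g''_{\b_c}(q_c),\qquad m:=\frac{q_c}{(1-q_c)^2},\qquad s:=\b_c\nu'(q_c).
\]
At $\b=\b_0=\b_c$ and $q=r=q_c$, we have that
\[
\nabla^2_{q,r}\Psi=\begin{bmatrix}m-\lambda&-m\\-m&m+\lambda/2\end{bmatrix},\qquad\partial_\b\nabla_{q,r}\Psi=\begin{bmatrix}s\\-s\end{bmatrix},\qquad\partial_\b^2\Psi=-\nu(q_c).
\]
The determinant of this Hessian is $-\lambda(m+\lambda)/2\ne0$. The implicit function theorem thus provides a critical point $(q_\star,r_\star)$, smooth in $(\b,\b_0)$ near $(\b_c,\b_c)$. By local uniqueness, $q_\star=r_\star$ when $\b=\b_0$. Solving the linearized equations at $(\b_c,\b_c)$ gives
\begin{equation}\label{eq:lin}
\partial_\b q_\star=\frac s{m+\lambda},\qquad\partial_\b r_\star=\frac{2s}{m+\lambda},\qquad\partial_\b^2\Sigma=\nu(q_c)+\frac{s^2}{m+\lambda}>0 .
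\end{equation}
In particular, $\partial_\b(r_\star-q_\star)>0$ near $(\b_c,\b_c)$, so $r_\star\le q_\star$ there for $\b\le\b_0$. By continuity, also $q_\star^2<r_\star$ and $|q_\star-q_c|\le\eta/2$ once $\b_1$ is close to $\b_c$.

\smallskip\noindent
(a). As $(q_\star,r_\star)$ is critical, $\partial_\b\Sigma=\b\nu(r_\star)-\b_0\nu(q_\star)$, which vanishes at $\b=\b_0$. By \eqref{eq:lin}, the difference $\Sigma(\b,\b_0)-\Sigma(\b_0,\b_0)$ is therefore comparable to $(\b_0-\b)^2$. Along the diagonal, $\Sigma(\b_0,\b_0)=-g_{\b_0}(q_\star)$ vanishes at $\b_c$ and has the derivative $-\b_0\nu(q_\star)$. It is thus comparable to $\b_c-\b_0$.

\smallskip\noindent
(b). As $(\b,\b_0)\to(\b_c,\b_c)$, we have $\gamma\to1$ and $\Sigma\to0$, and $q\mapsto\Psi(q,\gamma q)$ converges to $g_{\b_c}$ in $C^2$ on compact subsets of $[0,1)$. Fix neighborhoods of $0$ and $q_c$, of radius less than $\eta$ and contained in $[0,\bar r)$, on whose closures $g''_{\b_c}<0$. For $\b_1$ close to $\b_c$, the function $h$ is concave on each of them. Since $h(0)=h'(0)=0$, we have $h\le0$ on the first. Since $h(q_\star)=-\Sigma$ and $h'(q_\star)=0$, we have $h\le-\Sigma$ on the second. On the rest of $[0,1]$, Definition \ref{def:fo} and \eqref{eq:h-top} give $h\le-2\kappa$ for some fixed $\kappa>0$. As $h$ is even, it remains only to increase $\b_1$ so that $\Sigma\le\kappa$.

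\smallskip\noindent
(c). The first inequality of \eqref{eq:stable} reads $g''_\b(r_\star)\le0$, and holds by continuity. For $u$ in a fixed neighborhood of $q_c$, the second one follows from the concavity of $g_\b$ there. For larger $u$, the values $g_\b(u)\le g_{\b_c}(u)$ are bounded above by a negative constant, whereas $g_\b(r_\star)$ and $g'_\b(r_\star)$ tend to zero as $(\b,\b_0)\to(\b_c,\b_c)$.
\end{proof}

\end{document}
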